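# Twisted homological stability of slope two for general linear groups over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine where the rational homology of $\mathrm{GL}_n(\mathbb Z)$ stops being stable. For $n\ge14$ it is stable in degrees below $2n-4$ if $n$ is even, and below $2n-5$ if $n$ is odd. For $n\ge17$ neither bound can be raised. The best previous ranges had slope one. We also prove a slope two range with twisted coefficients, which is uniform outside an explicit family of highest weights. From it we deduce stability with respect to marked points, and stability for moduli spaces of homotopy handlebodies in a background space.

## 1. Introduction

A sequence of groups is homologically stable if, in each degree, its homology eventually stops changing. Once the stable homology is known, the length of the stable range decides how much has been computed for each individual group. In this paper we find this length, with rational coefficients, for the groups $\Gamma_n:=\mathrm{GL}_n(\mathbb Z)$ and the stabilisation maps
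$$\sigma_n\colon\Gamma_n\to\Gamma_{n+1},\qquad A\mapsto A\oplus1.$$

Borel [Bor] proved that the stable rational cohomology is an exterior algebra on classes of degrees $5,9,13,\dots$, with a stable range of slope $1/4$. Li and Sun [LSun] extended the range to degrees at most $n-2$, for all congruence subgroups. Kupers, Miller and Patzt [KMP] obtained slope one with $\mathbb Z[1/2]$-coefficients; see also [BMS]. Many unstable classes are known [Fra2, AMP, BCGP]. To our knowledge, it was open whether slope one is optimal for $\Gamma_n$ rationally.

**Stability with respect to the rank.** Put
$$N(n):=\begin{cases}2n-4&\text{if $n$ is even,}\\ 2n-5&\text{if $n$ is odd.}\end{cases}$$

**Theorem A.** *For $n\ge14$, the map*
$$(\sigma_n)_*\colon H_k(\Gamma_n;\mathbb Q)\to H_k(\Gamma_{n+1};\mathbb Q)$$
*is bijective for $k<N(n)$ and surjective for $k=N(n)$. For $n\ge17$, it is not injective for $k=N(n)$.*

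Thus, in degrees below $N(n)$, the rational cohomology of $\Gamma_n$ is Borel's exterior algebra. The unstable classes that we exhibit in degree $N(n)$ come from elliptic cusp forms.

**Twisted coefficients.** Let $E_\lambda$ be the irreducible algebraic representation of $\mathrm{GL}_n$ with highest weight $\lambda=(\lambda_1\ge\dots\ge\lambda_n)\in\mathbb Z^n$, and put $|\lambda|:=\sum|\lambda_i|$. We call $\lambda$ *exceptional* if some odd integer occurs at least $n-2$ times among its entries. The *tensorial* coefficient systems are those built from the standard representation and its dual; see §2.2.

**Theorem B.** *Let $n\ge14$.*

1. *If $\dim E_\lambda>1$ and $\lambda$ is not exceptional, then $H_k(\Gamma_n;E_\lambda)=0$ for $k\le2n-6$.*
2. *If $\lambda\ne0$, then $H_k(\Gamma_n;E_\lambda)=0$ for $k\le2n-5-|\lambda|$.*
3. *If $F$ is a tensorial coefficient system of degree at most $d$, then $H_k(\Gamma_n;F_n)\to H_k(\Gamma_{n+1};F_{n+1})$ is bijective for $k\le2n-6-d$.*

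**Remark 1.1.** The determinant is exceptional, and it does have cohomology in degree $n-1$ for large even $n$; see Remark 3.4. So Theorem A has no analogue for $\mathrm{SL}_n(\mathbb Z)$. In particular, it cannot follow from an argument that treats all congruence subgroups alike.

**Stability with respect to marked points.** For $s\ge1$, let
$$\Gamma_{n,s}:=\left\{\begin{pmatrix}A&v\\0&I_{s-1}\end{pmatrix}\right\}\subset\Gamma_{n+s-1}.$$
This is the group $(\mathbb Z^n)^{s-1}\rtimes\Gamma_n$ of homotopy classes of self-equivalences of the $n$-torus fixing $s$ marked points. Inserting a zero column at the start of $v$ defines $\mu\colon\Gamma_{n,s}\to\Gamma_{n,s+1}$. There is also an inclusion $\nu\colon\Gamma_{n,s+1}\to\Gamma_{n+1,s}$. The composite $\nu\mu$ is the stabilisation in the rank.

**Theorem C.** *For $n\ge14$ and $s\ge1$, the map $\mu$ is a rational homology isomorphism in degrees $k\le2n-5$. The same holds for $\nu$ in degrees $k<N(n)$.*

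**Moduli spaces of homotopy handlebodies.** Fix $m\ge3$. The $(2m+1)$-dimensional handlebody of genus $n$ has the homotopy type of $W_n:=\bigvee_nS^m$. Let $G_n$ be the monoid of pointed self-equivalences of $W_n$. For an $m$-connected pointed space $X$, put
$$\mathcal M_n(X):=\mathrm{Map}_*(W_n,X)_{hG_n}.$$
Extending self-equivalences by the identity, and maps to $X$ by the constant map, gives $\mathcal M_n(X)\to\mathcal M_{n+1}(X)$.

**Theorem D.** *For $n\ge14$, this map is a rational homology isomorphism in degrees $k\le2n-7$.*

**Method and earlier work.** For Theorems C and D, we follow the scheme that Lindell and Soulié [LS] use for handlebody groups, which builds on [RWW]:

- prove a twisted theorem whose range is controlled by the degree of the coefficients;
- factor the stabilisation map through the addition of a marking;
- treat moduli spaces by showing that the homology of a fibre is a coefficient system of finite degree.

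Their input is the connectivity of a complex of destabilisations. We know of no connectivity theorem strong enough to give slope two, and Theorems A and B rest instead on Franke's filtration of the space of automorphic forms [Fra1].

This filtration has been used to obtain vanishing ranges before, for instance in [LSch, Gro]. Lemma 3.1(a) is the case of $\mathrm{GL}_n$ of a length estimate of Li and Schwermer [LSch]. The part of the cohomology supported on characters of the torus was computed by Franke [Fra2], so the injectivity of Borel's classes in our range is not new. What we add is a bound on *all* other contributions. Below degree $2n-5$, only two shapes of contribution are possible, and at level one a sign excludes both unless $\lambda$ is exceptional.

**Conventions and notation.** Our statements about homology are unaffected by extending scalars and dualising, and the hypotheses on $\lambda$ are invariant under $E_\lambda\mapsto E_\lambda^*$. We therefore work with complex cohomology in §2.1, §2.3 and §§3.1–3.3. A *segment* is a finite non-empty set of consecutive integers. We write $c(B)$ for the average of a finite set $B\subset\mathbb Z$.

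## 2. Background

We recall the invariant forms in §2.1 and fix our coefficient systems in §2.2. In §2.3 we state the results on automorphic forms that we use.

### 2.1. Recollections on invariant forms

Put $J_n^*:=H^*(\mathfrak{sl}_n,\mathrm O(n);\mathbb C)$. This is the algebra of $\mathrm{GL}_n(\mathbb R)$-invariant forms on the space of positive definite quadratic forms up to scaling. It maps to $H^*(\Gamma_n;\mathbb C)$ by the *Borel map*, compatibly with $\sigma_n$. The following is the classical computation of the cohomology of $\mathrm{SU}(n)/\mathrm{SO}(n)$; see [Bor, §10].

**Lemma 2.1.**

- (a) *The algebra $J_n^*$ is exterior on generators of degrees $4j+1$, for $1\le j\le(n-1)/2$. The restriction $J_{n+1}^k\to J_n^k$ is bijective for $k\le2n$.*
- (b) *If $e$ is even, then $H^*(\mathfrak{sl}_n,\mathrm O(n);\det^e)=J_n^*$. If $e$ is odd, then this cohomology vanishes in degrees below $n$.*

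For odd $e$, the cohomology is zero if $n$ is odd, and consists of the multiples of the Euler form if $n$ is even.

### 2.2. Finite degree coefficient systems

Let $V_n:=\mathbb Q^n$. The inclusion $V_n\to V_{n+1}$ and the extension by zero $V_n^*\to V_{n+1}^*$ make
$$T^{p,q}_n:=V_n^{\otimes p}\otimes(V_n^*)^{\otimes q}$$
into a coefficient system for the groups $\Gamma_n$.

**Definition 2.2.** A coefficient system is *tensorial of degree at most $d$* if it is a direct summand of a direct sum of systems $T^{p,q}$ with $p+q\le d$.

Degrees add under tensor products. Symmetric, exterior and Lie powers of tensorial systems are tensorial, being summands of tensor powers. Every constituent $E_\lambda$ of $T_n^{p,q}$ satisfies $|\lambda|\le p+q$, since this inequality holds for all weights of $T^{p,q}_n$.

### 2.3. Automorphic framework

Fix $\lambda$. Let $\mathcal A$ be the $(\mathfrak{sl}_n,\mathrm O(n))$-module of automorphic forms on $\Gamma_n\backslash\mathrm{GL}_n(\mathbb R)/\mathbb R_{>0}$ whose generalised infinitesimal character is that of $E_\lambda^*$. For an $(\mathfrak{sl}_n,\mathrm O(n))$-module $U$, we abbreviate
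$$\mathsf H^*(U):=H^*(\mathfrak{sl}_n,\mathrm O(n);U\otimes E_\lambda).$$

**Induced modules.** A *discrete representation of level one* of $\mathrm{GL}_m$ is an irreducible subrepresentation of $L^2(\mathbb R_{>0}\mathrm{GL}_m(\mathbb Q)\backslash\mathrm{GL}_m(\mathbb A))$ that is unramified at every prime.

Let $n=n_1+\dots+n_t$, with standard parabolic subgroup $P$. Let $\pi=(\pi_1,\dots,\pi_t)$, where $\pi_i$ is a discrete representation of level one of $\mathrm{GL}_{n_i}$. Let $\theta\in\mathbb R^t$ satisfy $\sum n_i\theta_i=0$. We write $I(\pi,\theta)$ for the normalised induction from $P(\mathbb R)$ of
$$\bigotimes_i\bigl(\pi_{i,\infty}\otimes|\det|^{\theta_i}\bigr)\otimes\mathcal S.$$
Here $\mathcal S$ is the algebra of polynomial functions on the Lie algebra of the split centre of the Levi subgroup modulo scalars, with its action by translations. We call $\theta$ *dominant* if $\theta_1\ge\dots\ge\theta_t$.

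The next statement is [Fra1, Theorems 14 and 18] after taking $\mathrm{GL}_n(\widehat{\mathbb Z})$-invariants; see also [Gro, §3].

**Theorem 2.3 (Franke).** *There is an isomorphism $H^*(\Gamma_n;E_\lambda)\cong\mathsf H^*(\mathcal A)$. Moreover, $\mathcal A$ has a submodule $\mathcal A_0$ with the following properties.*

- (a) *The module $\mathcal A/\mathcal A_0$ has a finite filtration whose quotients are finite sums of direct summands of modules $I(\pi,\theta)$, with $\theta$ dominant and non-zero.*
- (b) *The module $\mathcal A_0$ is a direct sum indexed by the tuples $\pi$, up to reordering, for which $I(\pi,0)$ has the generalised infinitesimal character of $E_\lambda^*$. The term indexed by $\pi$ is a direct summand of $I(\pi,0)$. It is all of $I(\pi,0)$ if the $\pi_i$ are pairwise non-isomorphic.*
- (c) *The terms with $t=1$ are the square-integrable forms.*

The direct summands in (a) and (b) are Franke's colimits over finite groupoids of intertwining operators. The submodule $\mathcal A_0$ is the last step of his filtration.

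**Cohomology of induced modules.** Put
$$Z_\lambda:=\{\lambda_j+n-j\mid1\le j\le n\}.$$
Let $B=(B_1,\dots,B_t)$ be an ordered partition of $Z_\lambda$ into *blocks*, with $|B_i|=n_i$. List the elements of $B_1$ in decreasing order, then those of $B_2$, and so on. This gives a sequence $(y_1,\dots,y_n)$. Let $F_i$ be the irreducible representation of $\mathrm{GL}_{n_i}$ whose highest weight consists of the numbers $y_j-(n-j)$ with $y_j\in B_i$.

An *inversion* is a pair $(x,y)\in B_i\times B_j$ with $i<j$ and $x<y$. Let $\ell(B)$ be the number of inversions. These partitions index the Kostant representatives for $P$, and $\ell(B)$ is the length of the representative. Shapiro's lemma and Kostant's theorem give the following formula; see [BW, III.3.3] and [Fra1, §7.4].

**Theorem 2.4.** *There is an isomorphism*
$$\mathsf H^k(I(\pi,\theta))\cong\bigoplus_B\ \bigoplus_{k_1+\dots+k_t=k-\ell(B)}\ \bigotimes_iH^{k_i}(\mathfrak{sl}_{n_i},\mathrm O(n_i);\pi_{i,\infty}\otimes F_i),$$
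*where $B$ runs over the partitions with $\theta_i=c(Z_\lambda)-c(B_i)$ for all $i$.*

Thus, for dominant $\theta$, only partitions with $c(B_1)\le\dots\le c(B_t)$ occur.

**The discrete spectrum.** By Mœglin and Waldspurger [MW], a discrete representation $\pi$ of $\mathrm{GL}_m$ is the Langlands quotient attached to a factorisation $m=ab$ and a cuspidal representation $\tau$ of $\mathrm{GL}_a$. We call $(a,b)$ its *type*. Put
$$R(a,b):=\tfrac14\bigl(m^2-ab^2+2b\lfloor a/2\rfloor\bigr).$$
We shall use the values $R(2,1)=1$, $R(3,1)=2$, $R(4,1)=4$ and $R(2,2)=3$.

**Theorem 2.5.** *Let $\pi$ be a discrete representation of level one of $\mathrm{GL}_m$, of type $(a,b)$. Suppose that $H^*(\mathfrak{sl}_m,\mathrm O(m);\pi_\infty\otimes E_\xi)\ne0$.*

- (a) *The set $Z_\xi$ is a disjoint union of $a$ segments of size $b$, and it is symmetric about its average.*
- (b) *The cohomology vanishes in degrees below $R(a,b)$.*
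- (c) *If $a=1$, then $\pi$ is trivial.*
- (d) *If $a=2$, then $\tau$ comes from a cuspidal eigenform for $\mathrm{SL}_2(\mathbb Z)$ of weight $\kappa$, where $\kappa-1$ is the distance between the averages of the two segments.*

*Conversely, let $b\in\{1,2\}$ and let $\pi$ be the representation of type $(2,b)$ attached to such an eigenform. If $Z_\xi$ is as in (a) and (d), then the cohomology is non-zero in degree $R(2,b)$.*

These facts are standard; see [Spe, VZ] and [FS, §5]. We recall how they fit together. By Wigner's lemma, $\pi_\infty$ has the infinitesimal character of $E_\xi^*$. Hence a twist of $\tau$ is regular algebraic, and $\tau_\infty$ is tempered by Clozel's purity lemma [Clo, Lemme 4.9]. This gives (a) and (d).

The representation $\pi_\infty$ is then cohomologically induced from a unitary character of
$$L=\mathrm{GL}_b(\mathbb C)^{\lfloor a/2\rfloor}\times\mathrm{GL}_b(\mathbb R)^{a-2\lfloor a/2\rfloor}.$$
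Its $(\mathfrak{sl}_m,\mathrm{SO}(m))$-cohomology starts in half the difference between the dimensions of the symmetric spaces of $\mathrm{GL}_m(\mathbb R)$ and $L$. This number is $R(a,b)$, which gives (b). For $a=2$ we have $\pi_\infty\cong\pi_\infty\otimes\mathrm{sgn}\det$, so passing from $\mathrm{SO}(m)$ to $\mathrm O(m)$ halves the cohomology. This gives the converse.

Finally, (c) holds because $\mathbb A^\times=\mathbb Q^\times\,\mathbb R_{>0}\,\widehat{\mathbb Z}^\times$. It says that the sign character cannot occur at infinity, and it is the main use that we make of level one.

## 3. Homological stability with twisted coefficients

We bound the degrees in which Franke's quotients have cohomology in §3.1. We deduce the stability statements in §3.2 and their optimality in §3.3. Marked points are treated in §3.4.

### 3.1. A lower bound for the degree

A *datum* for $\lambda$ is a pair $(B,\pi)$ as in §2.3 such that $c(B_1)\le\dots\le c(B_t)$ and each
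$$H^*(\mathfrak{sl}_{n_i},\mathrm O(n_i);\pi_{i,\infty}\otimes F_i)$$
is non-zero. Let $d_i$ be the lowest degree in which this cohomology is non-zero. The *degree* of the datum is
$$D:=\ell(B)+d_1+\dots+d_t.$$

We say that the block $B_i$ has the type $(a_i,b_i)$ of $\pi_i$, and call it *trivial* if $a_i=1$. The set attached to $F_i$ is a translate of $B_i$. So Theorem 2.5(a) shows that $B_i$ is symmetric and is a union of $a_i$ segments of size $b_i$. A datum is *constant* if it consists of a single trivial block.

**Lemma 3.1.** *Let $(B,\pi)$ be a datum.*

- (a) *For $i<j$, at least half of the pairs in $B_i\times B_j$ are inversions. If one of the two blocks lies entirely below the other, then all of them are.*
- (b) *Let $B_i$ be a trivial block. The number $u$ of inversions involving an element $x\in B_i$ does not depend on $x$. The entries of $\lambda$ corresponding to $B_i$ have a common value $e$, and $F_i=\det^{e'}$ with $e'\equiv e+u \pmod 2$.*

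*Proof.* (a) Consider the involution
$$(x,y)\mapsto\bigl(2c(B_i)-x,\ 2c(B_j)-y\bigr)$$
of $B_i\times B_j$. Since $c(B_i)\le c(B_j)$, it sends every pair with $x>y$ to an inversion. If one block lies entirely below the other, then the inequality between the averages shows that the lower one is $B_i$.

(b) The block $B_i$ is a segment, so each element outside it lies on the same side of all its elements. This proves the first claim. Consecutive integers in $Z_\lambda$ come from equal entries of $\lambda$, which proves the second.

Suppose that $x=\lambda_j+n-j\in B_i$ appears as $y_{j'}$. The corresponding entry of the highest weight of $F_i$ is $e+j'-j$. Now $j'-j$ is the number of smaller elements placed before $x$, minus the number of larger elements placed after $x$. The sum of these two numbers is $u$. ∎

**Proposition 3.2.** *Let $n\ge14$. Every non-constant datum has degree $D\ge2n-4$, except possibly in the following two cases.*

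- (i) *The weight $\lambda$ is exceptional. In this case $D\ge n-1$.*
- (ii) *The datum consists of a trivial block of size $n-4$ and a block of type $(2,2)$. In this case $D\ge2n-5$, and if $\lambda=0$ and $D=2n-5$, then $n$ is odd.*

*Proof.* Let $m$ be the largest of the $b_i$.

First suppose that $m\le n/2$. By Lemma 3.1(a) and Theorem 2.5(b),
$$D\ \ge\ \frac12\sum_{i<j}n_in_j+\frac14\sum_i(n_i^2-a_ib_i^2)\ =\ \frac14\Bigl(n^2-\sum_ia_ib_i^2\Bigr).$$
Since $\sum a_ib_i^2\le mn\le n^2/2$, we get $D\ge n^2/8$. This is at least $2n-4$ for $n\ge14$.

Now suppose that $m>n/2$. A block with $b_i=m$ must have $a_i=1$, so it is a trivial block $S$ of size $m$. Put $r:=n-m$, which is positive because the datum is not constant. Let $u$ and $e$ be as in Lemma 3.1(b) for the block $S$. Then
$$D=mu+d_S+D',\tag{3.1}$$
where $d_S$ is the term $d_i$ of $S$, and $D'$ is the sum of the other $d_i$ and the number of inversions not involving $S$.

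By Lemma 3.1(a), another block of size $j$ contributes at least $j/2$ to $u$. If that block is trivial, then it is a segment and contributes exactly $j$. In particular $u\ge1$ and $r\le2u$. We distinguish four cases.

*Case $u\ge4$.* Here $D\ge4m>2n$.

*Case $u=3$.* Here $r\le6$, so $D\ge3(n-6)\ge2n-4$.

*Case $u=2$.* Here $r\le4$ and $D\ge2n-2r+D'$. If $r\le2$, we are done.

If $r=3$, then the other blocks are not all trivial. They are therefore either one block of type $(3,1)$, or a block of type $(2,1)$ together with a singleton. In the first situation $D'\ge R(3,1)=2$. In the second there is at least one inversion between the two blocks, so $D'\ge1+R(2,1)=2$. Hence $D\ge2n-4$.

If $r=4$, then none of the other blocks is trivial, and there are three possibilities.

- There is one block of type $(4,1)$. Then $D'\ge4$.
- There are two blocks of type $(2,1)$. They have at least two inversions between them, so $D'\ge2+1+1=4$.
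- There is one block of type $(2,2)$. Then $D'\ge3$.

The first two give $D\ge2n-4$. The third gives $D\ge2n-5$ and is case (ii).

Suppose in addition that $\lambda=0$ in the third possibility. The two segments of the block of type $(2,2)$ lie on opposite sides of $S$, since otherwise $u=4$ by Lemma 3.1(a). They are therefore $\{0,1\}$ and $\{n-2,n-1\}$. By Theorem 2.5(d), there is a non-zero cusp form of level one and weight $n-1$. So $n$ is odd.

*Case $u=1$.* Here $r\le2$, so $m\ge n-2$.

If $e$ is even, then the representation attached to $S$ is an odd power of the determinant, by Lemma 3.1(b). The automorphic representation attached to $S$ is trivial, by Theorem 2.5(c). Lemma 2.1(b) therefore gives $d_S\ge m$, and (3.1) gives $D\ge2m\ge2n-4$.

If $e$ is odd, then $\lambda$ is exceptional. For $r=1$ we have $D\ge m=n-1$. For $r=2$ the other elements form a block of type $(2,1)$, so $D\ge m+1=n-1$. This is case (i). ∎

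### 3.2. Proof of the stability statements

Let $\mathcal C\subset\mathcal A$ be the submodule of constant functions. It is zero unless $\dim E_\lambda=1$. By Theorem 2.3(c), it is the summand of $\mathcal A_0$ belonging to the constant datum. For $\lambda=0$, the map $\mathsf H^*(\mathcal C)\to\mathsf H^*(\mathcal A)$ is the Borel map.

**Lemma 3.3.** *Suppose that all non-constant data for $\lambda$ have degree at least $D_0$. Then:*

- (a) *the map $\mathsf H^k(\mathcal C)\to H^k(\Gamma_n;E_\lambda)$ is bijective for $k<D_0$;*
- (b) *the map $\mathsf H^k(\mathcal A_0)\to H^k(\Gamma_n;E_\lambda)$ is injective for $k\le D_0$.*

*Proof.* By Theorems 2.3 and 2.4, the modules $\mathcal A/\mathcal C$ and $\mathcal A/\mathcal A_0$ have finite filtrations whose quotients have no cohomology in degrees below $D_0$. Hence these two modules have none either. Both claims follow from the long exact sequences. ∎

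*Proof of the first statement of Theorem A.* The weight $0$ is not exceptional. By Proposition 3.2, we may take $D_0=N(n)$ in Lemma 3.3. Thus the Borel map
$$J_n^k\to H^k(\Gamma_n;\mathbb C)$$
is bijective for $k<N(n)$. It is injective for $k=N(n)$, since $\mathcal C$ is a direct summand of $\mathcal A_0$.

Since $N(n+1)>N(n)$, the Borel map for $\Gamma_{n+1}$ is bijective for all $k\le N(n)$. By Lemma 2.1(a), the restriction map $H^k(\Gamma_{n+1};\mathbb C)\to H^k(\Gamma_n;\mathbb C)$ is therefore identified with the Borel map for $\Gamma_n$ when $k\le N(n)$. Dualising gives the claim. ∎

*Proof of Theorem B.* (1) Here $\mathcal C=0$, and Proposition 3.2 allows us to take $D_0=2n-5$.

(2) Let $\lambda\ne0$. We claim that every datum satisfies
$$D+|\lambda|\ge2n-4.$$
In case (i) of Proposition 3.2, we have $D\ge n-1$ and $|\lambda|\ge n-2$. In case (ii), we have $D\ge2n-5$ and $|\lambda|\ge1$. The other non-constant data have $D\ge2n-4$.

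For the constant datum, $E_\lambda=\det^e$ with $e\ne0$. If $e$ is even, then $|\lambda|\ge2n$. If $e$ is odd, then $|\lambda|\ge n$, and $D\ge n$ by Lemma 2.1(b). This proves the claim, and the result follows from Lemma 3.3(a).

(3) Homology commutes with direct sums, and a retract of an isomorphism is an isomorphism. So we may assume that $F=T^{p,q}$ with $p+q\le d$, and that $d\le2n-6$.

Let $\bar F_n$ be the largest quotient of $F_n$ on which the algebraic group $\mathrm{GL}_n$ acts trivially. The kernel of $F_n\to\bar F_n$ is a direct summand of $F_n$. It is a sum of representations $E_\lambda$ with $0<|\lambda|\le d$. By (2), for $k\le2n-6-d$ we obtain isomorphisms
$$H_k(\Gamma_n;F_n)\cong H_k(\Gamma_n;\mathbb Q)\otimes\bar F_n,$$
and likewise for $n+1$. They are compatible with stabilisation.

If $p\ne q$, then $\bar F_n$ and $\bar F_{n+1}$ vanish, as the scalars act non-trivially. If $p=q$, then $p\le n$. By the fundamental theorems of invariant theory, the $p!$ complete contractions then form a basis of the duals of both $\bar F_n$ and $\bar F_{n+1}$. The contractions are compatible with $F_n\to F_{n+1}$, so $\bar F_n\to\bar F_{n+1}$ is bijective. We conclude by the first statement of Theorem A. ∎

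### 3.3. Optimality of the range

*Proof of the second statement of Theorem A.* Let $\lambda=0$ and $n\ge17$, and put $S:=\{2,\dots,n-3\}$. Recall that there is a cuspidal eigenform of level one in every even weight at least $16$. We construct a non-constant datum of degree $N(n)$ in which all blocks have the same average, so that $\theta=0$.

If $n$ is odd, take
$$B=\bigl(\{0,1,n-2,n-1\},\ S\bigr).$$
Let $\pi_1$ be the representation of type $(2,2)$ attached to an eigenform of weight $n-1$, and let $\pi_2$ be trivial. We have $\ell(B)=2(n-4)$, and $d_1=3$ by Theorem 2.5. Each element of $S$ is involved in two inversions, so $d_2=0$ by Lemmas 3.1(b) and 2.1(b). Hence $D=2n-5$.

If $n$ is even, take
$$B=\bigl(\{0,n-1\},\ \{1,n-2\},\ S\bigr).$$
Let $\pi_1$ and $\pi_2$ be the cuspidal representations attached to eigenforms of weights $n$ and $n-2$, and let $\pi_3$ be trivial. We have $\ell(B)=2(n-4)+2$ and $d_1=d_2=1$. As before, $d_3=0$. Hence $D=2n-4$.

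In both cases the $\pi_i$ are pairwise non-isomorphic. By Theorem 2.3(b), the module $\mathcal C\oplus I(\pi,0)$ is a direct summand of $\mathcal A_0$. By Theorem 2.4, we have $\mathsf H^{N(n)}(I(\pi,0))\ne0$. By Lemma 3.3(b), the map
$$J_n^{N(n)}\oplus\mathsf H^{N(n)}(I(\pi,0))\longrightarrow H^{N(n)}(\Gamma_n;\mathbb C)$$
is injective. So the Borel map is not surjective in degree $N(n)$. We saw in §3.2 that its image in this degree is the image of restriction from $\Gamma_{n+1}$. Dually, $(\sigma_n)_*$ is not injective in degree $N(n)$. ∎

**Remark 3.4.** Let $n\ge16$ be even and let $E_\lambda=\det$. Take $B=(\{1,n\},\{2,\dots,n-1\})$, with an eigenform of weight $n$ on the first block and the trivial representation on the second. This is a datum with $\theta=0$ and $D=n-1$. By Proposition 3.2, Lemma 3.3(b) applies with $D_0=n-1$, and shows that
$$H^{n-1}(\Gamma_n;\det)\ne0.$$
This group is the summand of $H^{n-1}(\mathrm{SL}_n(\mathbb Z);\mathbb C)$ on which $\Gamma_n/\mathrm{SL}_n(\mathbb Z)$ acts by the sign. It consists of unstable classes, since the stable classes are invariant.

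### 3.4. Independence of the number of marked points

*Proof of Theorem C.* The split extension $(\mathbb Z^n)^{s-1}\to\Gamma_{n,s}\to\Gamma_n$ gives a spectral sequence
$$E^2_{p,q}=H_p\bigl(\Gamma_n;\Lambda^q(V_n\otimes\mathbb Q^{s-1})\bigr)\Longrightarrow H_{p+q}(\Gamma_{n,s};\mathbb Q).$$
For $q\ge1$, every constituent $E_\lambda$ of the coefficients has $\lambda$ a partition of $q$. By Theorem B(2), we have $E^2_{p,q}=0$ whenever $q\ge1$ and $p+q\le2n-5$. The bottom row survives, because the extension splits. So the projection $\Gamma_{n,s}\to\Gamma_n$ is a rational homology isomorphism in degrees at most $2n-5$.

The map $\mu$ commutes with these projections, which proves the first claim. The composite $\nu\mu$ covers $\sigma_n$, so it is an isomorphism in degrees below $N(n)$ by Theorem A. Since $\mu$ is an isomorphism in these degrees, so is $\nu$. ∎

## 4. Moduli spaces of homotopy handlebodies

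We prove Theorem D by passing twisted stability up a tower of fibrations, as in [LS, §4].

### 4.1. Stability and fibrations

Fix $n\ge14$. Consider a map of connected spaces $Y_n\to Y_{n+1}$ lying over $B\Gamma_n\to B\Gamma_{n+1}$. We say that it has *property* (S) if, for every $d$ and every tensorial system $F$ of degree at most $d$, the map
$$H_k(Y_n;F_n)\to H_k(Y_{n+1};F_{n+1})$$
is surjective for $k+d\le2n-6$ and bijective for $k+d\le2n-7$. By Theorem B(3), the map $B\Gamma_n\to B\Gamma_{n+1}$ has property (S).

**Lemma 4.1.** *Let $Y_n\to Y_{n+1}$ have property (S), and let $Y'_n\to Y'_{n+1}$ be a map of fibrations over it, with connected fibres $\Phi_n$ and $\Phi_{n+1}$. Suppose that, for every $q$, the map of local systems*
$$H_q(\Phi_n;\mathbb Q)\to H_q(\Phi_{n+1};\mathbb Q)$$
*is pulled back from a tensorial system of degree at most $q$. Then $Y'_n\to Y'_{n+1}$ has property (S).*

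*Proof.* Let $F$ have degree at most $d$, and put $L:=2n-6-d$. We compare the Serre spectral sequence
$$E^2_{p,q}=H_p\bigl(Y_n;H_q(\Phi_n;\mathbb Q)\otimes F_n\bigr)\Longrightarrow H_{p+q}(Y'_n;F_n)$$
with the one for $n+1$. The coefficients in row $q$ have degree at most $q+d$. So the map of $E^2$-pages is surjective for $p+q\le L$ and bijective for $p+q\le L-1$.

Every differential lowers the total degree by one. These two properties therefore pass from each page to the next, and then to the abutments. ∎

### 4.2. Proof of Theorem D

We first show that $BG_n\to BG_{n+1}$ has property (S). We have $\pi_1(BG_n)=\Gamma_n$, and for $j\ge2$ we have
$$\pi_j(BG_n)\cong\operatorname{Hom}\bigl(H_m(W_n),\pi_{m+j-1}(W_n)\bigr).$$
These isomorphisms are $\Gamma_n$-equivariant and compatible with stabilisation.

The Lie algebra $\pi_{*+1}(W_n)\otimes\mathbb Q$ is the free graded Lie algebra on $V_n$ placed in degree $m-1$. Hence, for $j\ge2$, the group $\pi_j(BG_n)\otimes\mathbb Q$ vanishes unless $j=(t-1)(m-1)+1$ for some $t\ge2$. In that case it is the tensor product of $V_n^*$ with the part of the free Lie algebra of bracket length $t$. This is a tensorial system of degree at most $t+1$. Since $m\ge3$ and $t\ge2$, we have
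$$t+1\le2t-1\le j.$$

The rational homology of $K(\pi_j(BG_n),j)$ is concentrated in degrees $q=ij$, where it is the $i$-th symmetric or exterior power of $\pi_j(BG_n)\otimes\mathbb Q$. It is therefore tensorial of degree at most $q$. By Lemma 4.1 and induction, every stage of the Postnikov tower has property (S). Homology in a given degree is computed by a finite stage, so $BG_n\to BG_{n+1}$ has property (S).

Next, consider the fibration $\mathcal M_n(X)\to BG_n$. Its fibre is
$$\mathrm{Map}_*(W_n,X)=(\Omega^mX)^n,$$
which is connected because $X$ is $m$-connected. Every pointed self-equivalence of $W_n$ is homotopic to a suspension, and so acts on this fibre by a loop map. By the Milnor–Moore theorem, the rational homology of the fibre is thus, equivariantly and compatibly with stabilisation, the free graded-commutative algebra on
$$\bigoplus_{i\ge1}V_n^*\otimes\pi_{m+i}(X),$$
where the $i$-th summand is placed in degree $i$. Its part of degree $q$ is tensorial of degree at most $q$.

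A last application of Lemma 4.1 shows that $\mathcal M_n(X)\to\mathcal M_{n+1}(X)$ has property (S). Taking $F=\mathbb Q$ and $d=0$ proves the theorem. ∎
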